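\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Hy}{\mathbb{H}}
\newcommand{\C}{\mathcal{C}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\Z}{\mathcal{Z}}
\newcommand{\e}{\varepsilon}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lema}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{definition}
\newtheorem{ex}[thm]{Example}
\numberwithin{equation}{section}

\begin{document}

\title[The hyperbolic plane in $\R^4$]{Isometric Immersions of the Hyperbolic Plane into $\R^4$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the hyperbolic plane admits a $C^\infty$ isometric immersion into $\R^4$. More generally, every smooth Riemannian metric on the plane or on the cylinder is induced by a smooth immersion into an arbitrarily small ball of $\R^4$. The proof combines an open mapping theorem with a self-similar family of flat tori, along which a surjectivity index of the linearized problem stays bounded below.
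\end{abstract}

\maketitle

\section{Introduction}

A classical question in differential geometry asks for the smallest Euclidean space in which a given Riemannian surface $(M,g)$ can be realized, that is, for the least $N$ such that the equation
$$
\ip{dX}{dX}=g
$$
has a smooth solution $X:M\to\R^N$. The test case is the hyperbolic plane $\Hy^2$. Hilbert \cite{Hilbert} showed that $N=3$ is impossible for it, and Efimov \cite{Efimov} extended this to $C^2$ immersions of complete surfaces with curvature $K\le -1$. Smoothness matters here, since $C^1$ solutions with $N=3$ exist by the work of Kuiper \cite{Kuiper}.

In the positive direction, Blanu\v{s}a \cite{Blanusa} embedded $\Hy^2$ smoothly in $\R^6$ in 1955. In 1960 Rozendorn \cite{Rozendorn} adapted the construction to immerse in $\R^5$ the metrics
$$
du^2+G(u)^2\,dv^2,
$$
which include that of $\Hy^2$. Along the same lines, Henke \cite{Henke} immersed the hyperbolic space $\Hy^n$ in $\R^{4n-3}$. As far as we know, the remaining case $N=4$ has been open since Rozendorn's work. Surveys of the problem can be found in \cite{Borisenko} and \cite{Gromov2}.

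Several partial results are known in $\R^4$. Poznyak \cite{Poznyak} immersed every compact part of a Riemannian plane, and Gromov \cite[\S3.2.4]{Gromov} studied compact surfaces in low codimension. Sabitov \cite{Sabitov} realized the whole of $\Hy^2$ by a map which is piecewise analytic but only Lipschitz. There are also complete smooth surfaces in $\R^4$ with $K\le-1$ (see Perelman \cite{Perelman}), but their metric is not prescribed.

The purpose of this paper is to show that $\Hy^2$ has a smooth isometric immersion into $\R^4$, and that the same is true of every Riemannian metric on the plane. To pass from approximate to exact solutions we use results of Jaramillo, Lajara and Madiedo \cite{JLM}. In their open mapping theorem, the size of the ball covered by a nonlinear map is determined by a uniform lower bound for Rabier's {\it surjectivity index} \cite{Rabier}
$$
\nu(T)=\inf_{\|y^*\|=1}\|T^*y^*\|
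$$
of its linearizations. Under strong magnification every metric is almost flat. We therefore look for a family of flat immersions which is wide enough to follow the metric over the whole plane, and along which the relevant index does not degenerate. Only the smooth case of the results in \cite{JLM} will be needed.

The paper is organized in two further sections. In Section 2 we introduce {\it regular} maps (Definition \ref{regular}). The product of two circles is not regular, but a flat torus built on a closed {\it nonplanar} curve is (Example \ref{tori}). Such a curve can be deformed into its own triple cover (Example \ref{curves}), so it can be lengthened indefinitely within a compact family of shapes. This yields approximate solutions on the whole plane (Proposition \ref{approx}). Repeated changes of frequency also occur in \cite{Blanusa} and \cite{Rozendorn}, where they cost extra dimensions. We then solve the linearized problem with uniform bounds (Proposition \ref{linear}). Here we use Nash's algebraic elimination \cite{Nash}. In $\R^4$ it leaves one underdetermined first-order equation, a situation considered in \cite{Gromov}. The loss of derivatives is avoided by a device of G\"unther \cite{Gunther}. In Section 3 we prove an open mapping theorem at regular maps (Theorem \ref{open}) and deduce the result for $\Hy^2$ (Corollary \ref{H2}). We then treat arbitrary metrics on the plane and on the cylinder, with no assumption on completeness or curvature (Theorem \ref{main}). Finally, we lower Henke's dimension for $\Hy^n$ to $4n-4$ (Corollary \ref{Hn}).

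\section{Regular maps}

This section contains the approximate solutions and the linear theory. We begin with some notation. Smooth means $C^\infty$, and $(u,v)$ are the coordinates of $\R^2$. Given smooth functions $\rho>0$ and $\theta$ on $\R^2$, we put
\begin{equation}\label{metric}
g=\rho^2\,(du^2+e^{2\theta}dv^2),\qquad E_1=\partial_u,\qquad E_2=e^{-\theta}\partial_v .
\end{equation}
Note that $[E_1,E_2]=-(E_1\theta)E_2$. We call $g$ {\it $\e$-slow} if, on all of $\R^2$,
$$
|E_{i_1}\cdots E_{i_k}\theta|\le\e\quad\text{and}\quad |E_{i_1}\cdots E_{i_k}\log\rho|\le\e\qquad(1\le k\le10).
$$
The functions $\theta$ and $\log\rho$ themselves may be unbounded. Throughout this section, $g$ is $\e$-slow with $\e\le1/10$.

For $p=(u_0,v_0)$, consider the affine chart
$$
\pi_p(x)=(u_0+x_1,\ v_0+e^{-\theta(p)}x_2).
$$
In this chart $E_1=\partial_1$ and $E_2=\omega\partial_2$, where $\omega=e^{\theta(p)-\theta}$ satisfies
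$$
\omega(0)=1,\qquad \partial_1\omega=-\omega E_1\theta,\qquad \partial_2\omega=-E_2\theta .
$$
Hence $1/2\le\omega\le2$ on $[-2,2]^2$, and the derivatives of $\omega$ up to order $10$ are bounded there by an absolute constant. For $0\le k\le6$, let $\C^k$ be the Banach space of scalar or vector functions with
$$
\|f\|_k=\sup_p\|f\circ\pi_p\|_{C^{k,1/2}([-1,1]^2)}<\infty .
$$
The following facts hold with absolute constants. Replacing $[-1,1]^2$ by $[-2,2]^2$ gives an equivalent norm, since overlapping charts differ by affine maps of bounded distortion. Multiplication is bounded on $\C^k$, and $E_i:\C^{k+1}\to\C^k$ is bounded for $k\le5$. The norm $\|f\|_k$ is controlled by the suprema of $|E_{i_1}\cdots E_{i_j}f|$ for $0\le j\le k+1$.

Put $\ell_i=E_i\log\rho$ and $D_i=E_i+\ell_i$. For $X:\R^2\to\R^4$ we write
$$
X_i=D_iX,\qquad I(X)_{ij}=\ip{X_i}{X_j},\qquad Y_{ij}=(E_i-\ell_i)X_j+(E_j-\ell_j)X_i .
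$$
Since $E_i(\rho X)=\rho X_i$, the map $\rho X$ is an isometric immersion of $g$ exactly when $I(X)_{ij}=\delta_{ij}$. By the Leibniz rule,
\begin{equation}\label{expansion}
\begin{aligned}
I(X+W)_{ij}&=I(X)_{ij}+(LW)_{ij}+\ip{D_iW}{D_jW},\\
(LW)_{ij}&:=E_i\ip{X_j}{W}+E_j\ip{X_i}{W}-\ip{Y_{ij}}{W}.
\end{aligned}
\end{equation}
Suppose that $X_1,X_2,Y_{11},Y_{22}$ form a basis of $\R^4$ at every point. Then we define functions $a_i,b_i$ by
\begin{equation}\label{relation}
Y_{12}=a_1X_1+a_2X_2+b_1Y_{11}+b_2Y_{22},
\end{equation}
vector fields $F_1=E_2-2b_1E_1$ and $F_2=E_1-2b_2E_2$, and an operator acting on pairs of functions $w=(w_1,w_2)$ by
$$
\D w=F_1w_1+F_2w_2-a_1w_1-a_2w_2 .
$$
This is the operator whose surjectivity index has to be controlled.

\begin{defn}\label{regular}
Let $A\ge1$. A smooth map $X:\R^2\to\R^4$ is $A$-regular if:
\begin{enumerate}
\item[(i)] $\|X\|_6\le A$, and $|\det(X_1,X_2,Y_{11},Y_{22})|\ge1/A$ everywhere;
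\item[(ii)] $|b_1b_2|\le1/8$ everywhere;
\item[(iii)] there is a smooth pair $Z=(Z_1,Z_2)$ such that $\|Z\|_4\le A$ and $\D Z\le-1/2$ everywhere.
\end{enumerate}
\end{defn}

By (i) and Cramer's rule, $\|a_i\|_4$ and $\|b_i\|_4$ are bounded in terms of $A$. The essential condition is (iii), as the next two examples show. In both of them $\rho=1$ and $\theta=0$.

\begin{ex}
For $X=(\cos u,\sin u,\cos v,\sin v)$ we have $Y_{12}=0$ and $\D w=\partial_vw_1+\partial_uw_2$. If $w$ is bounded, the mean of $\D w$ over a square tends to zero as the square grows. So $X$ is not regular. \hfill$\square$
\end{ex}

\begin{ex}\label{tori}
Let $\gamma:\R\to\R^3$ be a smooth periodic curve of unit speed and curvature $\kappa>0$, not contained in a plane. Let $T,N,B$ be its Frenet frame, $\tau$ its torsion, and $m=\tau/\kappa$. The Frenet equations give $(B+mT)'=m'T$. The function $m$ is not constant. Otherwise $B+mT$ would be a constant vector whose product with $\gamma'$ equals $m$. Periodicity would force $m=0$, and $\gamma$ would be planar.

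Fix $r>0$ with $r\sup|m'|<1$, and put $t(u)=r\cos(u/r)$ and $z(u)=r\sin(u/r)$. The equation $v=s+t(u)m(s)$ defines a smooth function $s=s(u,v)$ with $s_v>0$. Set
$$
X^\gamma(u,v)=\gamma(s)+t(u)\,(B+mT)(s)+z(u)\,e_4\ \in\R^3\oplus\R e_4 .
$$
This doubly periodic map is the composition of a round cylinder with the rectifying developable of $\gamma$ times a line (see \cite{DT} for such compositions). Differentiating, we find
$$
X^\gamma_u=t'B+z'e_4,\qquad X^\gamma_v=T,
$$
so $X^\gamma$ induces the metric $du^2+dv^2$. Furthermore,
$$
X^\gamma_{uu}=t''B+z''e_4-t'\tau s_uN,\qquad X^\gamma_{vv}=\kappa s_vN,\qquad X^\gamma_{uv}=b\,X^\gamma_{vv},
$$
where $b=b^\gamma=s_u/s_v=-t'(u)m(s)$. Thus $X^\gamma_u,X^\gamma_v,X^\gamma_{uu},X^\gamma_{vv}$ are everywhere independent, we have $a_1=a_2=b_1=0$ and $b_2=b$, and
$$
\D w=\partial_vw_1+\partial_uw_2-2b\,\partial_vw_2 .
$$
Let $\beta(u)$ be the mean of $b_v^2$ with respect to $v$, and let $\bar\beta$ be the mean of $\beta$. Since $m$ is not constant, $\bar\beta>0$. Define
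$$
Z_2=\int_0^u\Big(\frac{\beta}{\bar\beta}-1\Big)du-\frac{b_v}{2\bar\beta},\qquad
Z_1=-\int_0^v\big(1+\partial_uZ_2-2b\,\partial_vZ_2\big)\,dv .
$$
The function $Z_2$ is doubly periodic. The mean of $bb_{vv}$ with respect to $v$ is $-\beta$, so the last integrand has mean zero in $v$, and $Z_1$ is doubly periodic too. The pair $Z^\gamma=(Z_1,Z_2)$ satisfies $\D Z^\gamma=-1$. Hence $X^\gamma$ is $A$-regular for some $A$. Observe that $X^\gamma$, $b^\gamma$ and $Z^\gamma$ do not depend on which period of $\gamma$ is used to compute the means. \hfill$\square$
\end{ex}

Next we deform a curve into its triple cover. Feldman \cite{Feldman} showed that this can be done through curves of positive curvature. We give an explicit deformation, which also avoids planar curves.

\begin{ex}\label{curves}
There is a smooth family $(\gamma_\lambda)_{\lambda\in\R}$ of nonplanar periodic curves in $\R^3$, of unit speed and positive curvature, such that
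\begin{equation}\label{selfsimilar}
\gamma_{\lambda+\log3}=\gamma_\lambda\ \text{ for all }\lambda,\qquad
\gamma_\lambda(s+e^\lambda)=\gamma_\lambda(s)\ \text{ for }\lambda\ge0 .
\end{equation}
To see this, let $0\le\alpha\le\pi/2$, $c=\cos\alpha$ and $d=\sin\alpha$. Let $O_\alpha$ be the rotation of angle $2\alpha$ about the first axis, and put
$$
V_\alpha(x)=O_\alpha\begin{pmatrix}c^2\cos x+d^2\cos3x\\ c^2\sin x-d^2\sin3x\\ 2cd\sin2x+\eta\,(c^2\cos2x-d^2\cos6x)\end{pmatrix}.
$$
For $\eta=0$ we have $|V_\alpha|=1$ and
$$
|V_\alpha'|^2=c^4+9d^4+c^2d^2(8+2\cos4x)\ge1 .
$$
So we can fix a small $\eta>0$ such that $V_\alpha\times V_\alpha'$ never vanishes. The three entries of the column above are nonzero, have mean zero and are mutually orthogonal in $L^2(0,2\pi)$. Therefore $x\mapsto\int_0^xV_\alpha$, $0\le x\le2\pi$, is a closed nonplanar curve of positive curvature. Moreover, $V_{\pi/2}(x)=V_0(3x)$.

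Dilate this curve about the origin to have length $1$, and parametrize it by arc length from $x=0$. We obtain a smooth family of $1$-periodic curves $\Gamma_\alpha$ with $\Gamma_{\pi/2}(s)=\frac13\Gamma_0(3s)$. Take a smooth function $\alpha:[0,\log3]\to[0,\pi/2]$ which equals $0$ near $0$ and $\pi/2$ near $\log3$, and set
$$
\gamma_\lambda(s)=e^\lambda\,\Gamma_{\alpha(\lambda)}(e^{-\lambda}s),\qquad 0\le\lambda\le\log3 .
$$
Near $\lambda=0$ this is $e^\lambda\Gamma_0(e^{-\lambda}s)$. Near $\lambda=\log3$ it is the same expression with $\lambda-\log3$ in place of $\lambda$. Hence the extension with period $\log3$ in $\lambda$ is smooth, and it satisfies \eqref{selfsimilar}. \hfill$\square$
\end{ex}

We now let the parameter $\lambda$ follow the function $\theta$.

\begin{prop}\label{approx}
There are absolute constants $A\ge1$ and $\e_0>0$ with the following property. If $g$ is $\e$-slow and $\e\le\e_0$, then there is an $A$-regular map $X$ such that
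$$
\|I(X)_{ij}-\delta_{ij}\|_3\le A\e .
$$
If $\theta$ is nonnegative and $1$-periodic in $v$, then $X$ and $Z$ are $1$-periodic in $v$.
\end{prop}

\begin{proof}
By \eqref{selfsimilar} and compactness, a single $r>0$ is admissible in Example \ref{tori} for all the curves $\gamma_\lambda$. Let $\mathcal P$ be the class of smooth scalar or vector functions $H(\lambda,u,v)$ on $\R^3$ which are $2\pi r$-periodic in $u$, are $1$-periodic in $v$ when $\lambda\ge0$, and satisfy
$$
H(\lambda+\log3,u,v)=H(\lambda,u,3v).
$$
This class is stable under sums, products and the operators
$$
\partial_\lambda,\qquad d_1=\partial_u,\qquad d_2=e^{-\lambda}\partial_v .
$$
A function in $\mathcal P$ takes all its values on $[0,\log3]\times[0,2\pi r]\times[0,1]$. So it is bounded, and if it has no zeros it is bounded away from zero.

Let $\X$, $\mathfrak b$ and $\Z$ be the functions whose values at $(\lambda,u,v)$ are those of $X^{\gamma_\lambda}$, $b^{\gamma_\lambda}$ and $Z^{\gamma_\lambda}$ at $(u,e^\lambda v)$. They are smooth for $\lambda>0$, where the means can be computed over the period $e^\lambda$. By \eqref{selfsimilar} they are smooth everywhere and belong to $\mathcal P$. Example \ref{tori} gives
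\begin{equation}\label{model}
\begin{gathered}
\ip{d_i\X}{d_j\X}=\delta_{ij},\qquad \det(d_1\X,d_2\X,d_1^2\X,d_2^2\X)\ne0,\\
d_1d_2\X=\mathfrak b\,d_2^2\X,\qquad d_2\Z_1+d_1\Z_2-2\mathfrak b\,d_2\Z_2=-1 .
\end{gathered}
\end{equation}

For $H\in\mathcal P$ put $H^\sharp(u,v)=H(\theta(u,v),u,v)$. The chain rule reads
\begin{equation}\label{chain}
E_iH^\sharp=(d_iH)^\sharp+(E_i\theta)\,(\partial_\lambda H)^\sharp .
\end{equation}
Iterating it, we see that $\|H^\sharp\|_6$ is bounded by a constant depending only on $H$.

Take $X=\X^\sharp$ and $Z=\Z^\sharp$. Since $\|E_i\theta\|_5$ and $\|\ell_i\|_5$ are $O(\e)$, formula \eqref{chain} gives
$$
X_i=(d_i\X)^\sharp+O(\e)\ \text{ in }\C^5,\qquad Y_{ij}=2(d_id_j\X)^\sharp+O(\e)\ \text{ in }\C^4,
$$
with absolute constants. The first line of \eqref{model} now yields the estimate for $I(X)$ and, for small $\e$, condition (i). By the second line and Cramer's rule, the functions $a_1$, $a_2$, $b_1$ and $b_2-\mathfrak b^\sharp$ are uniformly $O(\e)$. This gives (ii). Together with \eqref{chain} and the last identity in \eqref{model}, it also gives $\D Z=-1+O(\e)$, and hence (iii). The periodicity is clear from the definition of $\mathcal P$.
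\end{proof}

We turn to the linearized problem, starting with a standard fact.

\begin{lema}\label{elliptic}
Let $k\in\{1,3\}$ and $P=\sum p_{ij}E_iE_j+\sum p_iE_i+p_0$. Suppose that the coefficients have norm at most $A$ in $\C^k$, that $\sum p_{ij}\xi_i\xi_j\ge|\xi|^2/A$, and that $p_0\le-1/2$. Then $P$ is injective on bounded $C^2$ functions, and $P:\C^{k+2}\to\C^k$ is an isomorphism with $\|P^{-1}\|$ bounded in terms of $A$.
\end{lema}

\begin{proof}
Suppose that $\psi$ is bounded, $P\psi=0$ and $S=\sup\psi>0$. Given $0<\eta<S$, choose $p$ with $\psi(p)>S-\eta$. The maximum of $\psi\circ\pi_p-\eta|x|^2$ over the closed unit disc is attained at an interior point. At that point $\psi>S-\eta$, and so
$$
0=P\psi\le C(A)\eta-(S-\eta)/2 .
$$
This is false for small $\eta$. Applying the same argument to $-\psi$, we obtain injectivity.

Given $f\in\C^k$, solve $P\psi_n=f$ on the Euclidean disc of radius $n$ with zero boundary values. The maximum principle gives $|\psi_n|\le2\sup|f|$. By the interior Schauder estimates \cite[Chapter 6]{GT}, a subsequence converges to a solution $\psi$ on $\R^2$ with the same bound. The same estimates in the charts $\pi_p$ give $\|\psi\|_{k+2}\le C(A)\|f\|_k$.
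\end{proof}

\begin{prop}\label{linear}
Let $X$ be $A$-regular. Then $\D:\C^4\times\C^4\to\C^3$ has a linear right inverse of norm at most $C(A)$; in particular, $\nu(\D)\ge1/C(A)$. Moreover, there is a linear operator $R$ of norm at most $C(A)$ which assigns to each pair $n=(n_i)$ and each symmetric matrix $h=(h_{ij})$, with entries in $\C^3$, a map $W=R(n,h)\in\C^3$ such that
\begin{equation}\label{lineq}
(LW)_{ij}+E_in_j+E_jn_i=h_{ij}.
\end{equation}
\end{prop}

\begin{proof}
For a function $\psi$, put $w_i=F_i\psi+Z_i\psi$. Then
\begin{equation}\label{P}
\D w=P\psi:=F_1^2\psi+F_2^2\psi+\sum_i(Z_i-a_i)F_i\psi+(\D Z)\,\psi .
\end{equation}
The determinant of $F_1,F_2$ in the frame $E_1,E_2$ is $4b_1b_2-1$. By (i) and (ii), $P$ is therefore uniformly elliptic, and its coefficients are bounded in $\C^3$ in terms of $A$. By (iii), Lemma \ref{elliptic} applies. For $f\in\C^3$, the choice $\psi=P^{-1}f\in\C^5$ gives $w\in\C^4$ with $\D w=f$.

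Use this right inverse to solve
$$
\D w=h_{12}-b_1h_{11}-b_2h_{22}-a_1n_1-a_2n_2 ,
$$
and define $W$ pointwise by the four conditions
$$
\ip{X_i}{W}=w_i-n_i,\qquad \ip{Y_{ii}}{W}=2E_iw_i-h_{ii}\qquad(i=1,2).
$$
By (i), $W$ belongs to $\C^3$ and satisfies the required bound. The left-hand side of \eqref{lineq} is $E_iw_j+E_jw_i-\ip{Y_{ij}}{W}$. For $i=j$ this equals $h_{ii}$. For $(i,j)=(1,2)$, by \eqref{relation}, it equals
$$
\D w+\sum_i(a_in_i+b_ih_{ii})=h_{12}.\qedhere
$$
\end{proof}

The quadratic term in \eqref{expansion} has one derivative fewer than $W$. G\"unther \cite{Gunther} observed that its rough part has the form $E_in_j+E_jn_i$. We include the proof in our setting.

\begin{lema}\label{gunther}
There are continuous quadratic maps $N_i$ and $M_{ij}=M_{ji}$ from $\C^3$ to $\C^3$, with norms bounded by an absolute constant, such that
$$
\ip{D_iW}{D_jW}=E_iN_j(W)+E_jN_i(W)+M_{ij}(W).
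$$
\end{lema}

\begin{proof}
Let $\Delta=E_1^2+E_2^2$ and $\Lambda=\Delta-1$. By Lemma \ref{elliptic},
$$
N_i=\Lambda^{-1}\ip{\Delta W}{D_iW}
$$
satisfies $\|N_i\|_3\le C\|W\|_3^2$. Define $M_{ij}\in\C^2$ by the identity in the statement. Then $\Lambda M_{ij}=S_{ij}$, where
$$
\begin{aligned}
S_{ij}={}&\Lambda\ip{D_iW}{D_jW}-E_i\ip{\Delta W}{D_jW}-E_j\ip{\Delta W}{D_iW}\\
&-[\Delta,E_i]N_j-[\Delta,E_j]N_i .
\end{aligned}
$$
When the first line is expanded, the terms with three derivatives on one factor add up to
$$
\ip{[\Delta,E_i]W}{D_jW}+\ip{[\Delta,E_j]W}{D_iW}.
$$
The commutators have order at most two. Thus $S_{ij}$ is a quadratic expression in the derivatives of $W$ of order at most two, plus a linear expression in those of $N_1,N_2$. Its coefficients are smooth and bounded in $\C^1$. Hence $\|S_{ij}\|_1\le C\|W\|_3^2$, and Lemma \ref{elliptic} gives $M_{ij}=\Lambda^{-1}S_{ij}\in\C^3$ with the required bound.
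\end{proof}

\section{Isometric immersions}

We now pass from approximate to exact solutions. We use the following statement, which is \cite[Theorem 3.1 and Lemma 3.6]{JLM} for the pseudo-Jacobian $\{f'\}$, and which is classical in this smooth case.

\medskip

$(\ast)$ {\it Let $f$ be a $C^1$ map from an open ball $B(0,r)$ of a Banach space into a Banach space. Suppose that every $T$ in the convex hull of $f'(B(0,r))$ is an isomorphism with $\nu(T)\ge1/2$. Then $f$ is injective, its image contains $B(f(0),r/2)$, and its inverse is $2$-Lipschitz.}

\medskip

The point of the next theorem is that its constants depend only on $A$.

\begin{thm}\label{open}
For each $A\ge1$ there are $\delta,C>0$ with the following property. Let $g$ be $\frac1{10}$-slow, let $X$ be $A$-regular, and let $h=(h_{ij})$ be a smooth symmetric matrix with $\|h\|_3<\delta$. Then there is a smooth map $W:\R^2\to\R^4$ such that
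$$
I(X+W)=I(X)+h\qquad\text{and}\qquad\|W\|_3\le C\|h\|_3 .
$$
If $\rho,\theta,X,Z$ and $h$ are $1$-periodic in $v$, then so is $W$.
\end{thm}

\begin{proof}
Define $f:\C^3\to\C^3$ by
$$
f(W)=W-R\big(N(W),-M(W)\big).
$$
Suppose that
\begin{equation}\label{fixed}
f(W)=R(0,h).
\end{equation}
Then $W=R(N(W),h-M(W))$. By \eqref{lineq} and Lemma \ref{gunther},
$$
(LW)_{ij}+\ip{D_iW}{D_jW}=h_{ij},
$$
which by \eqref{expansion} is the desired equation.

The map $f$ differs from the identity by a quadratic map whose norm is bounded in terms of $A$. So there is $r=r(A)>0$ such that $\|T-{\rm Id}\|\le1/2$ for every $T$ in the convex hull of $f'(B(0,r))$. By $(\ast)$, if $\delta$ is small then \eqref{fixed} has a unique solution $W$ in $B(0,r)$, and $\|W\|_3\le2\|R\|\,\|h\|_3$. In the periodic case, the translation $v\mapsto v+1$ is an isometry of $\C^3$ which commutes with $f$ and fixes $R(0,h)$. By uniqueness it fixes $W$.

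To prove that $W$ is smooth we use the parameter trick (see \cite{Angenent}). Fix $p\in\R^2$ and $\chi\in C_c^\infty(\R^2)$ with $\chi(p)=1$. For small $\xi\in\R^2$, let $T_\xi$ denote composition with the diffeomorphism $x\mapsto x+\chi(x)\xi$. There is an absolute constant $C_0$ such that $\|T_\xi^{-1}\|\le C_0$ on $\C^3$ for all sufficiently small $\xi$. Decreasing $\delta$, we may assume that $C_0\|W\|_3<r$.

Recall that $M_{ij}=\Lambda^{-1}S_{ij}$, with $S_{ij}$ written in terms of derivatives of order at most two. Thus $R$, $N$ and $M$ are built from pointwise products, differential operators with smooth coefficients, and the inverses of $\Lambda$ and of the operator $P$ in \eqref{P}. Conjugation by $T_\xi$ preserves products. It changes the coefficients of a differential operator only on a fixed compact set, and the new coefficients are jointly smooth in $\xi$ and the point. So the conjugated operators depend smoothly on $\xi$ in operator norm, and the same is true of the two inverses. It follows that
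$$
\Psi(\xi,V)=T_\xi\big(f(T_\xi^{-1}V)-R(0,h)\big)
$$
is a smooth map into $\C^3$, for small $\xi$ and $V\in\C^3$. Here we also use that $h$ is smooth.

We have $\Psi(0,W)=0$, and $\partial_V\Psi(0,W)=f'(W)$ is an isomorphism. The implicit function theorem gives a smooth map $\xi\mapsto V_\xi$ with $V_0=W$ and $\Psi(\xi,V_\xi)=0$. For small $\xi$, the function $T_\xi^{-1}V_\xi$ lies in $B(0,r)$ and solves \eqref{fixed}, so it equals $W$. Hence $W(p+\xi)=V_\xi(p)$, which is a smooth function of $\xi$.
\end{proof}

\begin{cor}\label{slow}
There are absolute constants $\e_1,C_1>0$ such that every $\e_1$-slow metric \eqref{metric} is induced by a smooth immersion $\rho\widetilde X:\R^2\to\R^4$ with $\|\widetilde X\|_3\le C_1$. If $\rho$ and $\theta$ are $1$-periodic in $v$ and $\theta\ge0$, then $\widetilde X$ is $1$-periodic in $v$.
\end{cor}

\begin{proof}
Take $X$ from Proposition \ref{approx} and put $h_{ij}=\delta_{ij}-I(X)_{ij}$. If $\e_1$ is small, Theorem \ref{open} applies, and we set $\widetilde X=X+W$.
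\end{proof}

This already settles the case of the hyperbolic plane.

\begin{cor}\label{H2}
The hyperbolic plane admits a $C^\infty$ isometric immersion into $\R^4$, with bounded image and bounded second fundamental form.
\end{cor}

\begin{proof}
Take $\rho=\e_1$ and $\theta=\e_1u$. The metric \eqref{metric} is $\e_1$-slow. In the coordinates $x=\e_1u$, $y=\e_1v$ it is $dx^2+e^{2x}dy^2$, which is the metric of $\Hy^2$. Both bounds follow from $\|\widetilde X\|_3\le C_1$.
\end{proof}

Since $\rho$ is allowed to decay, every metric on the plane is slow in suitable coordinates. This leads to our general result.

\begin{thm}\label{main}
Let $M$ be the plane $\R^2$ or the cylinder $\R\times S^1$, and let $g$ be any smooth Riemannian metric on $M$. Then $(M,g)$ admits a $C^\infty$ isometric immersion into every open ball of $\R^4$.
\end{thm}

The coordinates are obtained by applying the following lemma twice.

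\begin{lema}\label{reparam}
Let $J$ be an open interval, $\mu:J\to(0,\infty)$ a continuous function and $\e>0$. There is a smooth diffeomorphism $y:\R\to J$ such that
$$
0<y'\le\mu\circ y\qquad\text{and}\qquad|(\log y')^{(j)}|\le\e\quad(1\le j\le20).
$$
\end{lema}

\begin{proof}
We may assume that $\mu\le\min\{1,{\rm dist}(\cdot,\R\setminus J)\}$. Replacing $\mu(x)$ by $\inf_{x'\in J}(\mu(x')+|x-x'|)$, which is still positive, we may also assume that $\mu$ is $1$-Lipschitz. A maximal solution of $z'=\mu(z)$ is then a $C^1$ diffeomorphism $z:\R\to J$, and $\log z'$ is $1$-Lipschitz.

Let $y=z*\phi$, where $\phi\ge0$ is a mollifier supported in $[-1/4,1/4]$. Then $y$ maps $\R$ onto $J$, and
$$
e^{-1/4}z'\le y'\le e^{1/4}z',\qquad |y^{(j+1)}|=|z'*\phi^{(j)}|\le C_j\,y' .
$$
So each derivative of $\log y'$ of positive order is bounded. Also $|y-z|\le z'/2$, whence $\mu(y)\ge z'/2$ and $y'\le3\mu(y)$. For small $c>0$, the function $w\mapsto y(cw)$ has the required properties.
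\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
By a {\it strip} we mean a set $\{|t|\le t_0\}$, where $t$ is the first coordinate. We first find coordinates $(t,v)$, ranging over $\R^2$ or over $\R\times(\R/\mathbb Z)$, in which
$$
g=U^2dt^2+V^2dv^2,\qquad U,V>0,
$$
and the following condition holds:

\medskip

(B) {\it The functions $U$ and $U/V$, and the partial derivatives of $\log U$ and $\log V$ of orders $1,\dots,10$, are bounded on every strip.}

\medskip

On the cylinder, let $t$ be the projection onto $\R$. Its level sets are compact, so the flow of $\nabla t/|\nabla t|^2$ is complete. Transport a coordinate $v\in\R/\mathbb Z$ from $\{t=0\}$ along this flow. The coordinates $(t,v)$ are orthogonal, and (B) holds because strips are compact.

On the plane, the uniformization theorem allows us to write $g=e^{2\varphi}(dx^2+dy^2)$ on $\R\times J$, where $J$ is $\R$ or $(0,\infty)$. Choose a continuous function $\mu:J\to(0,1]$ which tends to zero at both ends of $J$ and satisfies
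$$
\mu(y)\Big(e^{\varphi}+\sum_{1\le|\alpha|\le20}|\partial^\alpha\varphi|\Big)(x,y)\le1\qquad\text{for }|x|\le1 .
$$
Let $y=y(w)$ be given by Lemma \ref{reparam} with $\e=1$, and put $x=t\,y'(w)$. Then $(t,w)\in\R^2$ are global coordinates. Writing
$$
l=(\log y')',\qquad q=1+t^2l^2,\qquad \Phi=\varphi+\log y',
$$
we have
$$
g=e^{2\Phi}\big((dt+tl\,dw)^2+dw^2\big)=e^{2\Phi}\Big(\frac{dt^2}{q}+q\Big(dw+\frac{tl}{q}\,dt\Big)^2\Big).
$$
On a given strip, the derivatives of $x$ and $y$ of orders $1,\dots,20$ are $O(y')$, and $|x|\le1$ outside a compact set. By the choice of $\mu$, the function $e^\Phi$ and the derivatives of $\Phi$ of orders $1,\dots,20$ are bounded on the strip.

Now let $w(t,v)$ solve $\partial_tw=-tl/q$ with $w(0,v)=v$. The right-hand side is bounded by $1/2$, and its derivatives up to order $19$ are bounded on strips. So $(t,v)\in\R^2$ are global coordinates. By Gronwall's inequality, $1/w_v$ and the derivatives of $w$ of orders $1,\dots,11$ are bounded on strips. The metric now has the required form, with
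$$
U=e^\Phi q^{-1/2},\qquad V=e^\Phi q^{1/2}w_v,
$$
and (B) follows.

Finally, in either case, fix $0<\e\le\min\{\e_1,1\}$ and substitute $t=t(u)$, where $t:\R\to\R$ is a diffeomorphism with $\sigma=t'>0$. The metric takes the form \eqref{metric}, with
$$
\rho=\sigma U,\quad \theta=\log V-\log U-\log\sigma,\quad E_1=\sigma\,\partial_t,\quad E_2=\sigma\,\frac UV\,\partial_v .
$$
Suppose that $\sigma\le1$ and that $|(\log\sigma)^{(j)}|\le\e/2$ for $1\le j\le20$, the derivatives being taken in $u$. By (B) and the Leibniz rule, there is a continuous function $K(t)\ge1$, independent of the substitution, such that $U\le K(t)$, $U/V\le K(t)$ and
$$
|E_{i_1}\cdots E_{i_k}\log U|+|E_{i_1}\cdots E_{i_k}\log V|\le\sigma K(t)\qquad(1\le k\le10).
$$
Choose $t(u)$ by Lemma \ref{reparam}, with $\mu=\e/(2K)$ and with $\e/2$ in place of $\e$. Then $g$ is $\e$-slow, $\rho\le\e$ and $\theta\ge0$. Corollary \ref{slow} gives a smooth isometric immersion of $\R^2$, which in the periodic case descends to the cylinder. Its image lies in the closed ball of radius $C_1\e$ about the origin, and $\e$ can be taken arbitrarily small.
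\end{proof}

We close with an application to hyperbolic spaces of higher dimension.

\begin{cor}\label{Hn}
For every $n\ge2$, the space $\Hy^n$ admits a $C^\infty$ isometric immersion into every open ball of $\R^{4n-4}$.
\end{cor}

\begin{proof}
By Theorem \ref{main}, the metric $\frac1{n-1}dx^2+e^{2x}dy^2$ is induced by a smooth map $F:\R^2\to\R^4$ with arbitrarily small image. The map
$$
(x,y_1,\dots,y_{n-1})\mapsto\big(F(x,y_1),\dots,F(x,y_{n-1})\big)
$$
induces $dx^2+e^{2x}(dy_1^2+\dots+dy_{n-1}^2)$, which is the metric of $\Hy^n$.
\end{proof}

\end{document}
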